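\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\agr}{agr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\poly}{poly}

\begin{document}
\title{Efficient list-decoding of explicit Reed-Solomon codes\\
within $O(\sqrt n)$ errors of capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

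\begin{abstract}
Reed-Solomon (RS) codes of rate $R$ over fields of large characteristic were
recently shown to be list-decodable from radius $1-R-\epsilon$ in polynomial
time, for every constant $\epsilon>0$. The exponent in the known running times is
at least exponential in $1/\epsilon$, so these algorithms are not efficient when
the gap $\epsilon$ tends to zero.

We construct explicit evaluation points for which a randomized algorithm finds,
in time $\poly(n,\log q)$, all codewords of the $[n,k]$-RS code that agree with a
received word in at least $k+\sqrt{2(n-k)}$ positions. A single polynomial
therefore bounds the running time for all gaps down to $\epsilon=\sqrt{2/n}$, and
at all rates. The list size matches the generalized Singleton bound up to lower
order terms. The field has $\poly(n)$-bit elements and may be taken to be prime.
At this radius and constant rate, $\Omega(\sqrt n)$ bits are necessary. The main
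idea is to take the evaluation points to be truncated solutions of one
differential equation. Differentiating a received word then yields further
received words with errors in the same positions.
\end{abstract}

\section{Introduction}

\noindent This paper asks how close to capacity a Reed-Solomon (RS) code can be
list-decoded in polynomial time. An $[n,k]$-RS code can interpolate any $k$
symbols of a received word, so $k$ agreements carry no information. We show that
for suitable evaluation points, $k+O(\sqrt n)$ agreements already suffice for
efficient decoding.

For many years the limit of efficient decoding was the Johnson radius
$1-\sqrt R$, where $R=k/n$. It is attained by the Guruswami-Sudan algorithm
\cite{GS}. Rudra and Wootters \cite{RW} showed that random RS codes of low rate
have small lists beyond this radius. Shangguan and Tamo \cite{ST} proved the
generalized Singleton bound, which limits the radius for list size $L$ to about
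$\frac{L}{L+1}(1-R)$. They conjectured that most RS codes over large fields attain
it, proved this for $L=2,3$, and gave explicit examples over fields of doubly
exponential size. Brakensiek, Gopi and Makam \cite{BGM} proved the conjecture, and
fields of linear size suffice to approach the bound \cite{GZ,AGL}. These results
are combinatorial. Shangguan and Tamo also asked whether a decoder can exploit the
structure of the evaluation points in order to pass the Johnson radius.

The algorithmic picture changed in 2026. Brakensiek, Chen, Putterman, Zhang and
Zheng \cite{BCPZZ} and Jeronimo \cite{Jer} decoded every RS code over a prime
field from radius $1-R-\epsilon$ in time $q^{O_\epsilon(1)}$; see also \cite{HKS}.
Alrabiah, Goyal and Guruswami \cite{AGG} and Yuan and Zhu \cite{YZ} constructed
explicit RS codes that in addition have lists of size $O(1/\epsilon)$, and
Chatterjee et al.\ \cite{CGGGRZ} gave quasipolynomial-time constructions with
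small lists.

All of these decoders are designed for constant $\epsilon$. The exponents in
\cite{BCPZZ,Jer} are bounded by $(1/\epsilon)^{O(1/\epsilon)}$, and \cite{YZ}
uses the same decoders. The construction in \cite{AGG} needs an extension degree
that is doubly exponential in $1/\epsilon$ (see the comparison in \cite{YZ}). Once
$\epsilon=o(1/\log n)$, these bounds are no better than exhaustive search. For
folded RS codes \cite{GR}, in contrast, a running time polynomial in both $n$ and
$1/\epsilon$ is known \cite{AHS}. For arbitrary evaluation points, decoding is
NP-hard when the number of agreements is very close to $k$ \cite{GV,GGG,WZ}. To
our knowledge, no family of RS codes of constant rate was known to be decodable
in polynomial time from $k+o(n)$ agreements.

\vspace{3mm}
{\bf Our contribution.}
\begin{itemize}
\item {\bf Decoding with a polynomially small gap.} We give explicit RS codes that
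are list-decodable in time $\poly(n,\log q)$ from $k+\sqrt{2(n-k)}$ agreements.
The same evaluation points work for every $k$.
\item {\bf Asymptotically optimal lists.} At gap $\epsilon\gg n^{-1/2}$ these
codes have list size at most $(1+o(1))\frac{1-R}{\epsilon}$.
\item {\bf Efficient decoding at the generalized Singleton bound.} The evaluation
points may be perturbed without affecting the decoder. Almost all perturbations
attain the generalized Singleton bound exactly. For all
$L\le\sqrt{(n-k)/2}-1$ the decoder reaches this bound, in time independent of $L$.
\end{itemize}

\subsection{Definitions and results}

\noindent The $[n,k]$-RS code defined by a vector $\vec\alpha\in\F_q^n$ with
distinct entries is
\[
\cC=\{(f(\alpha_1),\dots,f(\alpha_n)): f\in\F_q[x],\ \deg f<k\}.
\]
We write $\agr(\vec c,\vec y)$ for the number of coordinates on which $\vec c$ and
$\vec y$ agree. Throughout, $1\le k<n$ and
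\[
r=n-k,\qquad g=\lfloor\sqrt{2r}\rfloor,\qquad N=4n^2 .
\]

The field is given as $\F_q=\F_p[z]/(P)$, with $P$ irreducible of degree $\nu$. We
call it \emph{admissible} if it is of one of the following two types.
\begin{itemize}
\item \emph{Type I:} $p>N$ and $\nu\ge 8n^4$. Here we put $\ell=p$ and let
$\theta$ be the class of $z$.
\item \emph{Type II:} $p>2^{48n^9}$. Here we let $\ell$ be the least prime above
$N$, so that $\ell<2N$, and put $\theta=2^{6n^5}$.
\end{itemize}
Every field of characteristic greater than $N$ and size at least $2^{384n^{13}}$
is admissible. A field of Type I and size $2^{O(n^4\log n)}$ can be constructed
deterministically in time $\poly(n)$ \cite{Shoup}. In both cases we write
$F=\F_\ell$.

\begin{definition}[The evaluation vectors]\label{def:points}
For $i\in[n]$, let $a_i\in F[\tau]$ be a polynomial of degree less than $2N$ with
\begin{equation}\label{eq:ode}
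a_i(0)=i\qquad\text{and}\qquad(\tau+a_i)\,a_i'\equiv a_i\pmod{\tau^{N-1}}.
\end{equation}
Put $\alpha_i=a_i(\theta)$, where for Type II the coefficients of $a_i$ are read
as integers in $[0,\ell)$. We call $\vec\alpha$ a \emph{Lambert vector}.
\end{definition}

Write $a_{i,j}$ for the coefficient of $\tau^j$ in $a_i$. Comparing coefficients
of $\tau^{j-1}$ in \eqref{eq:ode} expresses $ij\,a_{i,j}$ in terms of the earlier
coefficients. Since $\ell>N$, this determines $a_{i,0},\dots,a_{i,N-1}$, and they
can be computed in polynomial time. The expansion begins
$i+\tau-\frac{\tau^2}{2i}+\frac{2\tau^3}{3i^2}-\cdots$. It is the expansion of the
solution of $a=i\,e^{\tau/a}$, which is expressed by Lambert's function.

The remaining $N$ coefficients of $a_i$ are free, and we call them its
\emph{tail}. Setting all tails to zero gives an explicit code. Distinct
polynomials of degree less than $2N$ have distinct values at $\theta$, so the
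$\alpha_i$ are distinct.

\begin{theorem}[Main theorem]\label{thm:main}
Let $\F_q$ be admissible and let $\cC$ be the $[n,k]$-RS code defined by a Lambert
vector. There is a randomized algorithm that, given any $\vec y\in\F_q^n$, runs in
time $\poly(n,\log q)$ and with probability at least $1-2^{-n}$ outputs the list
of all $\vec c\in\cC$ with
\[
\agr(\vec c,\vec y)\ \ge\ k+\big\lfloor\sqrt{2(n-k)}\big\rfloor .
\]
\end{theorem}

In other words, $r$ redundant symbols correct $r-\sqrt{2r}$ errors. This is also
of interest at high rates: if $r\to\infty$ and $r=o(n)$, the Johnson radius
corresponds to only $(1+o(1))r/2$ errors.

Theorem \ref{thm:main} requires special evaluation points and a large field,
whereas the decoders of \cite{BCPZZ,Jer} work for all evaluation points over small
prime fields. A large field is unavoidable at our radius. A uniformly random word
has on average at least $\frac14\binom{n}{k+g}q^{-g}$ codewords with exactly $k+g$
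agreements. At constant rate, a list of size $\poly(n,\log q)$ therefore forces
$\log q=\Omega(\sqrt n)$.

\subsection{Optimal list size}

\noindent Following \cite{ST}, a code is \emph{optimal $L$ list-decodable} if every
ball of relative radius $\frac{L}{L+1}(1-R)$ contains at most $L$ codewords. This
holds whenever any $L+1$ distinct codewords satisfy
\begin{equation}\label{eq:exact}
\sum_{j=0}^{L}\agr(\vec c_j,\vec y)\le n+Lk-1\qquad\text{for all }\vec y .
\end{equation}
Every Lambert vector achieves \eqref{eq:exact} up to an additive term that depends
only on $L$.

\begin{theorem}\label{thm:size}
Let $\cC$ be as in Theorem \ref{thm:main} and let $1\le L\le g$. For every
$\vec y$ and all distinct $\vec c_0,\dots,\vec c_L\in\cC$,
\[
\sum_{j=0}^{L}\agr(\vec c_j,\vec y)\le n+L(k-1)+\binom L2 .
\]
\end{theorem}

\begin{corollary}\label{cor:eps}
For every $\epsilon$ with $g/n\le\epsilon\le1-R$, the code $\cC$ can be
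list-decoded from radius $1-R-\epsilon$ in time $\poly(n,\log q)$, with list size
at most
\[
1+\frac{1-R-\epsilon}{\epsilon-g/(2n)}\ \le\ \frac{2(1-R)}{\epsilon}.
\]
\end{corollary}

Combining our construction with the theorem of \cite{BGM} removes the additive
term.

\begin{theorem}\label{thm:exact}
If the tails are chosen uniformly and independently, then with probability at
least $1-2^{-n}$ the code $\cC$ satisfies \eqref{eq:exact} for all $1\le L<n$. For
$L+1\le\sqrt{r/2}$, the algorithm of Theorem \ref{thm:main} decodes it from the
optimal radius $\frac{L}{L+1}(1-R)$.
\end{theorem}

\subsection{Outline of the paper}

\noindent Section \ref{sec:overview} describes the key ideas and fixes notation.
Section \ref{sec:wronskian} proves a Wronskian bound over a ring of truncated power
series. Section \ref{sec:lift} transfers received words from $\F_q$ to this ring.
Theorem \ref{thm:main} is proved in Section \ref{sec:decode}, and the bounds on the
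list size in Section \ref{sec:size}. Section \ref{sec:open} lists open questions.

\section{An overview of the key ideas and notations}\label{sec:overview}

\noindent Suppose for a moment that the alphabet is a field of functions of $\tau$,
and that the evaluation points satisfy $(\tau+a_i)a_i'=a_i$ exactly. Consider the
derivation
\begin{equation}\label{eq:D}
D=\tau\Big((\tau+x)\frac{\partial}{\partial\tau}+x\frac{\partial}{\partial x}\Big).
\end{equation}
If $f(a_i)=y_i$, then the chain rule gives $(Df)(a_i)=\tau(\tau+a_i)y_i'$. The
decoder can thus compute the values of $Df,D^2f,\dots$ at every correct position.
The price is that each application of $D$ raises the degree in $x$ by one.

With $k+g$ agreements we can afford the expressions $x^sD^jf$ with $s+j\le g$.
There are about $g^2/2$ of them. Once this number exceeds $r$, interpolation gives
a linear differential equation of order at most $g$ for $f$. The derivation $D$ has
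no nonconstant rational first integral of small degree, so the solutions form a
space of dimension at most $g$ over the small field $F$. This space can be searched
efficiently.

Three difficulties remain.
\begin{itemize}
\item[(i)] A finite field has no nonzero derivation. However, the parity checks of
our code are polynomials of small degree in $\theta$. We compute the relations of
small degree that the syndrome of $\vec y$ satisfies, and replace $\vec y$ by a word
over $F[\tau]/(\tau^N)$ that satisfies all of them.
\item[(ii)] The differential equation holds only modulo a power of $\tau$. We
control the loss of precision by using the fact that $D$ is homogeneous.
\item[(iii)] At finite precision some errors are invisible. One round of decoding
therefore finds only some of the error positions of each codeword. We delete these
and repeat, and a potential function shows that the resulting search tree is small.
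\end{itemize}

Several ingredients come from earlier work. The interpolation step follows the
linear-algebraic decoder of Guruswami and Wang \cite{GW}. Lemma \ref{lem:design} is
a subspace design property in the sense of \cite{GX}, and its proof adapts the
Wronskian method of Guruswami and Kopparty \cite{GK}. RS codes that are subspace
designs over a subfield were constructed in \cite{AGG}. Lemma \ref{lem:partition}
is the argument of Chen and Zhang \cite{CZ}. Lemma \ref{lem:prune} is the weighted
pruning of Ashvinkumar, Habib and Srivastava \cite{AHS}, which refines \cite{KRSW};
see also \cite{GG}. Our use of lattice reduction is in the spirit of \cite{LO}. The
new ingredients are the choice of evaluation points and the treatment of
(i)--(iii).

\subsection{Notations}

\noindent For $I\subseteq[n]$, let $\cC_I$ be the restriction of $\cC$ to $I$, and
let $r_I=|I|-k$. We write $u_+=\max\{u,0\}$ and
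\[
\kappa_m=k-1+\frac{m-1}{2},\qquad M_m=m\kappa_m=m(k-1)+\binom m2 .
\]

For $1\le e\le N$, let $\cO_e=F[\tau]/(\tau^e)$, and let $\cO_e[x]_{<k}$ be the set
of polynomials over $\cO_e$ of degree less than $k$. We identify an element of
$\cO_e[x]$ with its representative in $F[\tau,x]$ of $\tau$-degree less than $e$.
The differences $a_i-a_j$ with $i\ne j$ are units of $\cO_e$. Hence Lagrange
interpolation is valid over $\cO_e$, and a polynomial that vanishes at $a_i$ for
all $i\in A$ is divisible by $\prod_{i\in A}(x-a_i)$. Subspaces and dimensions are
over $F$ unless stated otherwise. For a subspace $U\subseteq\cO_e[x]$, let
\[
U(i)=\{f\in U: f(a_i)=0\text{ in }\cO_e\}.
\]

The \emph{order} $\ord f$ of a nonzero $f\in F[\tau,x]$ is the least total degree
of a monomial of $f$, and $\ord0=\infty$. The \emph{initial form} $\ini(f)$ is the
homogeneous part of $f$ of degree $\ord f$. If $\deg_xf<k$ and $\ord f=d$, then
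$\tau^{(d-k+1)_+}$ divides $f$.

\section{A Wronskian bound}\label{sec:wronskian}

\noindent We begin with two properties of the derivation \eqref{eq:D}.

\begin{lemma}\label{lem:D}
The derivation $D$ raises the degree in $x$ by at most one, and maps homogeneous
polynomials of degree $d$ to homogeneous polynomials of degree $d+1$. It preserves
the ideal $(\tau^v)$ of $F[\tau,x]$ for every $v$, and the ideal
$(\tau^e,x-a_i)$ for every $e\le N$ and $i\in[n]$.
\end{lemma}

\begin{proof}
The statements on degrees are clear from \eqref{eq:D}. For the ideals, note that
$D(\tau^v)=v(\tau+x)\tau^v$ and
\[
D(x-a_i)=\tau(1-a_i')(x-a_i)+\tau\big(a_i-(\tau+a_i)a_i'\big).
\]
The last term is divisible by $\tau^N$, by \eqref{eq:ode}.
\end{proof}

\begin{lemma}\label{lem:wronskian}
If $h_1,\dots,h_m\in F[\tau,x]$ are linearly independent over $F$ and have total
degree less than $\ell$, then $\det(D^jh_l)_{l\in[m],\,0\le j<m}\ne0$.
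Consequently, a nonzero operator $\sum_{j=0}^gA_jD^j$ with $A_j\in F[\tau,x]$
annihilates at most $g$ linearly independent polynomials of degree less than
$\ell$.
\end{lemma}

\begin{proof}
In any differential field, the Wronskian of $m$ elements vanishes if and only if
they are linearly dependent over the field of constants \cite{Kap}. We show that
the constants of $D$ in $F(\tau,x)$ form the field $F(\tau^\ell,x^\ell)$.

This field clearly consists of constants. Conversely, write a constant as
$h/h_0^\ell$ with polynomials $h,h_0$. Then $Dh=0$, so $D$ annihilates each
homogeneous part of $h$. On homogeneous polynomials of degree $d$ we have
$\tau^{-1}D=d+x\,\partial/\partial\tau$, and $x\,\partial/\partial\tau$ is
nilpotent there. A nonzero homogeneous part of $h$ therefore has degree divisible
by $\ell$ and is annihilated by $\partial/\partial\tau$. Thus
$h\in F[\tau^\ell,x^\ell]$.

The monomials $\tau^ux^v$ with $u,v<\ell$ are linearly independent over
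$F(\tau^\ell,x^\ell)$. Hence so are $h_1,\dots,h_m$, which proves the first claim.
The second follows by taking $m=g+1$.
\end{proof}

The next lemma is the main bound of this section. Its hypothesis says that every
nonzero element of $U$ is known to sufficient relative precision.

\begin{lemma}\label{lem:design}
Let $e\le N$, and let $U\subseteq\cO_e[x]_{<k}$ be a subspace of dimension $m$
whose nonzero elements all have order less than $e-M_m$. Then
\[
\sum_{i=1}^n\dim U(i)\le M_m .
\]
\end{lemma}

\begin{proof}
Assume $m\ge1$. For a basis $f_1,\dots,f_m$ of $U$, let
$\Omega=\det(D^jf_l)_{l\in[m],\,0\le j<m}\in F[\tau,x]$. A change of basis
multiplies $\Omega$ by a nonzero scalar. By Lemma \ref{lem:D},
$\deg_x\Omega\le M_m$.

Fix $i$ and let $m_i=\dim U(i)$. The initial forms of the elements of a subspace
span a graded space of the same dimension. We may therefore choose the basis so
that $\ini(f_1),\dots,\ini(f_m)$ are linearly independent and
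$f_1,\dots,f_{m_i}\in U(i)$. Let $d_l=\ord f_l$, and note that $d_l<N<\ell$. The
homogeneous part of $\Omega$ of degree $\sum_ld_l+\binom m2$ is
$\det(D^j\ini(f_l))$, which is nonzero by Lemma \ref{lem:wronskian}. In particular
$\Omega\ne0$. Write $\Omega=\tau^v\Omega^*$ with $\tau\nmid\Omega^*$. Up to a
scalar, $\Omega^*$ does not depend on $i$.

Let $v_l=(d_l-k+1)_+$. By Lemma \ref{lem:D}, the $l$-th row of the matrix is
divisible by $\tau^{v_l}$. Divide each row by this factor, and let $\Omega'$ be the
determinant of the result. Then $\Omega'$ contains a monomial of total degree
\[
\sum_l(d_l-v_l)+\binom m2\le M_m .
\]
Hence $\Omega'=\tau^w\Omega^*$ with $0\le w\le M_m$.

For $l\le m_i$, Lemma \ref{lem:D} shows that $(D^jf_l)(a_i)$ is divisible by
$\tau^e$. Since $e-v_l\ge e-d_l>M_m$, the entries of the divided $l$-th row lie in
the ideal $(\tau^{M_m+1},x-a_i)$. Therefore
\[
\tau^w\Omega^*=\Omega'\in\big(\tau^{M_m+1},(x-a_i)^{m_i}\big).
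\]
As $w\le M_m$, the remainder of $\Omega^*$ on division by the monic polynomial
$(x-a_i)^{m_i}$ is divisible by $\tau$. Setting $\tau=0$, we see that
$(x-i)^{m_i}$ divides $\Omega^*(0,x)$. This holds for every $i$, and
$\Omega^*(0,x)$ is a nonzero polynomial of degree at most $M_m$.
\end{proof}

Call a subspace $U\subseteq\cO_e[x]_{<k}$ \emph{regular} if $\dim U\le g$ and all
its nonzero elements have order less than $e-M_g$. Subspaces of a regular space are
regular, and Lemma \ref{lem:design} applies to each of them. An affine subspace is
called regular if its direction is. Regularity can be arranged by lowering the
precision.

\begin{lemma}\label{lem:precision}
Let $W\subseteq\cO_N[x]_{<k}$ be a subspace in which the elements of order at least
$N-g$ form a subspace of codimension at most $g$. Given a basis of $W$, one can
compute in polynomial time an integer $1\le e\le N$ such that the image of $W$ in
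$\cO_e[x]_{<k}$ is regular.
\end{lemma}

\begin{proof}
The orders of the elements of $W$ take at most $g$ values below $N-g$, and Gaussian
elimination finds these values. Let $h=M_g+k$. From $g^2\le2r$ we get
$h\le(g+1)k+r\le(g+1)n$ and $(g+1)^2\le4r+2\le4n-2$. Hence
$(g+1)h\le4n^2-2n\le N-g$. So there is an integer $c\ge0$ with $c+h\le N-g$ such
that no element of $W$ has order in $[c,c+h)$.

Put $e=c+M_g+1=c+h-k+1$. Elements of order at least $c+h$ are divisible by
$\tau^e$ and map to zero, so the image has dimension at most $g$. Every other
element has order less than $c$, and its image has the same order. Since
$c<e-M_g$, the image is regular.
\end{proof}

\section{Lifting received words to power series}\label{sec:lift}

\noindent We first recall the parity checks of an RS code. Let $|I|>k$, and let
$x_i$, $i\in I$, be elements of a commutative ring whose pairwise differences are
units. The \emph{syndrome} of a word $\vec z$ indexed by $I$ is the linear
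functional
\[
\sigma_{\vec z}(\Lambda)=\sum_{i\in I}
\frac{z_i\,\Lambda(x_i)}{\prod_{j\in I\setminus\{i\}}(x_i-x_j)}
\]
on polynomials $\Lambda$ of degree less than $r_I$.

\begin{fact}\label{fact:syndrome}
Every linear functional on these polynomials is the syndrome of some word. For
$A\subseteq I$ with $|A|>k$, the word $\vec z$ agrees on $A$ with a polynomial of
degree less than $k$ if and only if
\[
\sigma_{\vec z}\Big(x^s\prod_{i\in I\setminus A}(x-x_i)\Big)=0
\qquad\text{for all }0\le s<|A|-k .
\]
\end{fact}

\begin{proof}
The first claim follows from the invertibility of Vandermonde matrices. For the
second, let $u$ be the polynomial of degree less than $|A|$ that interpolates
$\vec z$ on $A$. If $\deg u<|A|-s$, then by Lagrange's formula the $s$-th expression
is the coefficient of $x^{|A|-1}$ in $x^su$. The claim follows by induction on $s$.
\end{proof}

The next lemma produces a word over $\cO_N$ that keeps all agreement sets of
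$\vec y$ and still contains a visible error.

\begin{lemma}[Lifting]\label{lem:lift}
Given $I\subseteq[n]$ and $\vec y\in\F_q^I\setminus\cC_I$, one can compute in
deterministic polynomial time a word $\vec z\in\cO_N^I$ with the following
properties.
\begin{enumerate}
\item No $f\in F[x]_{<k}$ satisfies $f(i)\equiv z_i\pmod\tau$ for all $i\in I$.
\item If $A\subseteq I$ and $\vec y|_A\in\cC_A$, then some $f\in\cO_N[x]_{<k}$
satisfies $f(a_i)=z_i$ for all $i\in A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\vec y\notin\cC_I$, we have $|I|>k$ and $\sigma_{\vec y}\ne0$, where the
syndrome is taken at the points $\alpha_i$. Call the polynomial
\[
\Lambda(\tau,x)=x^s\prod_{i\in I\setminus A}\big(x-a_i(\tau)\big)
\]
a \emph{locator} if $A\subseteq I$, $\vec y|_A\in\cC_A$ and $0\le s<|A|-k$. Every
locator satisfies
\begin{equation}\label{eq:box}
\deg_x\Lambda<r_I,\qquad\deg_\tau\Lambda<2nN=8n^3,
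\end{equation}
and $\sigma_{\vec y}(\Lambda(\theta,x))=0$ by Fact \ref{fact:syndrome}. We regard a
polynomial satisfying \eqref{eq:box} as a vector of $r_I$ polynomials in $\tau$. The
determinant of $r_I$ such vectors has degree less than $8n^4$.

We claim that one can compute vectors $b_1,\dots,b_j\in F[\tau]^{r_I}$ whose
$F$-span contains all locators and whose rank over $F(\tau)$ is less than $r_I$.

\vspace{5pt}
\noindent\textbf{Type I.} Take a basis of the $F$-space of all
$\Lambda\in F[\tau,x]$ that satisfy \eqref{eq:box} and
$\sigma_{\vec y}(\Lambda(\theta,x))=0$. Any $r_I$ of these vectors become linearly
dependent at $\tau=\theta$, since they are then annihilated by the nonzero
functional $\sigma_{\vec y}$. Their determinant thus vanishes at $\theta$. Its
degree is less than $\nu$, so it is the zero polynomial.

\vspace{5pt}
\noindent\textbf{Type II.} Regard the $a_i$, and hence the locators, as polynomials
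over $\Z$. Choose an $\F_p$-linear map $\lambda:\F_q\to\F_p$ such that
$\lambda\circ\sigma_{\vec y}$ is nonzero on $\F_p[x]_{<r_I}$. The polynomials
$\Lambda\in\Z[\tau,x]$ that satisfy \eqref{eq:box} and
$\lambda(\sigma_{\vec y}(\Lambda(\theta,x)))=0$ form a lattice of rank $d\le8n^4$,
given by one congruence modulo $p$. This lattice contains all locators. Since
$\|x-a_i\|_1\le4N^2$, the coefficient vector of a locator has $\ell_1$-norm at most
$H=(64n^4)^n$.

The LLL algorithm \cite{LLL} computes in polynomial time a basis $b_1,\dots,b_d$ of
the lattice whose Gram-Schmidt vectors satisfy
$\|b_i\|_2\le2^{(j-1)/2}\|b_j^*\|_2$ for all $i\le j$. Let $j$ be the largest index
with $\|b_j^*\|_2\le H$, and let $j=0$ if there is none. A lattice vector whose last
nonzero coordinate in this basis has index $j'$ has length at least
$\|b_{j'}^*\|_2$. So every locator is an integer combination of $b_1,\dots,b_j$.
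Moreover, for $i\le j$,
\[
\|b_i\|_1\le\sqrt d\,2^{d/2}H\le2^{6n^4}.
\]
Let $\Delta\in\Z[\tau]$ be the determinant of $r_I$ of these vectors. As before,
$p$ divides $\Delta(\theta)$. Also $\|\Delta\|_1\le2^{6n^4r_I}<\theta$, so
$|\Delta(\theta)|<\theta^{8n^4}<p$. Hence $\Delta(\theta)=0$ in $\Z$. If $\Delta$
were nonzero, its lowest nonzero coefficient would be divisible by $\theta$, which
is impossible. Thus $\Delta=0$, and reducing $b_1,\dots,b_j$ modulo $\ell$ proves
the claim.

\vspace{5pt}
In both cases, linear algebra over $F(\tau)$ now gives a nonzero functional
$\tilde\sigma\in F[\tau]^{r_I}$ that annihilates $b_1,\dots,b_j$, and hence all
locators. After dividing by a power of $\tau$, we may assume that
$\tilde\sigma\not\equiv0\pmod\tau$. Let $\vec z\in\cO_N^I$ be a word whose syndrome
at the points $a_i$ is $\tilde\sigma\bmod\tau^N$. Property 1 follows from Fact
\ref{fact:syndrome} over $F$, with $A=I$. Property 2 follows from Fact
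\ref{fact:syndrome} over $\cO_N$ if $|A|>k$, and from interpolation otherwise.
\end{proof}

\section{List-decoding from $k+\sqrt{2(n-k)}$ agreements}\label{sec:decode}

\subsection{A differential equation for the message}

\begin{lemma}\label{lem:interpolation}
Given $I\subseteq[n]$ with $|I|\ge k+g$ and $\vec z\in\cO_N^I$, one can compute in
deterministic polynomial time an integer $1\le e\le N$ and a set
$\cV\subseteq\cO_e[x]_{<k}$, which is empty or a regular affine subspace, with the
following property. If $f\in\cO_N[x]_{<k}$ satisfies $f(a_i)=z_i$ for at least
$k+g$ indices $i\in I$, then $f\bmod\tau^e\in\cV$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:D}, $D$ acts on $\cO_N[x]$ and preserves each ideal $(x-a_i)$. Let
$u\in\cO_N[x]$ satisfy $u(a_i)=z_i$ for all $i\in I$, and let
$G=\prod_{i\in I}(x-a_i)$.

For $s,j\ge0$ with $s+j\le g$, reduce $x^sD^ju$ modulo $G$ and record the
coefficients of $x^{k+g},\dots,x^{|I|-1}$. This gives $\binom{g+2}{2}>r$ vectors of
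length at most $r$, which we view as vectors over $F[\tau]$. Compute a linear
relation among them, with coefficients $c_{js}\in F[\tau]$ that are not all
divisible by $\tau$. Put
\[
A_j=\sum_{s=0}^{g-j}c_{js}x^s,\qquad\cL=\sum_{j=0}^gA_jD^j .
\]
By construction, the remainder $B\in\cO_N[x]$ of $\cL u$ modulo $G$ has degree less
than $k+g$.

Let $f$ be as in the statement. If $f(a_i)=z_i$, then $f-u\in(x-a_i)$, so
$\cL f-B\in(x-a_i)$. The polynomial $\cL f-B$ has degree less than $k+g$ and
vanishes at $k+g$ of the points $a_i$. Therefore
\begin{equation}\label{eq:linear}
\cL f=B\qquad\text{in }\cO_N[x].
\end{equation}
This is a system of $F$-linear equations in the $kN$ coefficients of $f$. Let
$W\subseteq\cO_N[x]_{<k}$ be the kernel of $\cL$.

We check the hypothesis of Lemma \ref{lem:precision} for $W$. Let
$\mu=\min_j(\ord A_j+j)$. Some $c_{js}$ has a nonzero constant term, so $\mu\le g$.
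Let $A_j^0$ be the homogeneous part of $A_j$ of degree $\mu-j$, and put
$\cL_0=\sum_jA_j^0D^j$. The $A_j^0$ are not all zero.

Suppose that $f\in W$ has order $d<N-g$. In $F[\tau,x]$, the homogeneous part of
$\cL f$ of degree $d+\mu<N$ equals $\cL_0\ini(f)$. Since $\cL f$ is divisible by
$\tau^N$, this part is zero. So the initial forms of all such $f$ are annihilated by
$\cL_0$, and by Lemma \ref{lem:wronskian} they span a space of dimension at most
$g$. This dimension equals the codimension in $W$ of the elements of order at least
$N-g$.

Take $e$ from Lemma \ref{lem:precision}, and let $\cV$ be the image modulo $\tau^e$
of the solution set of \eqref{eq:linear}.
\end{proof}

\subsection{Searching a regular subspace}

\noindent In this subsection $\cV\subseteq\cO_e[x]_{<k}$ is a regular affine
subspace, $\vec z\in\cO_e^I$, and
\[
H_i=\{f\in\cV:f(a_i)=z_i\}\qquad(i\in I).
\]
Let $V\subseteq\cV$ be an affine subspace with direction $U$ and dimension $m$. If
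$V\cap H_i$ is nonempty, its direction is $U(i)$. Lemma \ref{lem:design} therefore
gives
\begin{equation}\label{eq:affine}
\sum_{i\in I:\ V\cap H_i\ne\emptyset}\dim(V\cap H_i)\le m\kappa_m .
\end{equation}
We put $\kappa=k+g/2$, so that $\kappa_m\le\kappa$ for all $m\le g$. The next two
lemmas are the consequences of \eqref{eq:affine} found in \cite{CZ} and \cite{AHS}.
We include proofs of the forms that we need.

\begin{lemma}\label{lem:partition}
If $\cP\subseteq\cV$ is a nonempty set whose affine span has dimension $m$, then
\[
\sum_{i\in I}\big(|\cP\cap H_i|-1\big)_+\le(|\cP|-1)\kappa_m .
\]
\end{lemma}

\begin{proof}
We use induction on $|\cP|$. The case $|\cP|=1$ is trivial. Otherwise choose
affinely independent $f_0,\dots,f_m\in\cP$, and let $V_j$ be the affine span of
$f_0,\dots,f_j$, with $V_{-1}=\emptyset$. The sets
$\cP_j=\cP\cap(V_j\setminus V_{j-1})$ partition $\cP$ into $m+1\ge2$ nonempty
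parts. Points taken from distinct parts are affinely independent. So if $H_i$ meets
$s_i\ge1$ parts, then $\dim(V_m\cap H_i)\ge s_i-1$, and
\[
|\cP\cap H_i|-1=(s_i-1)+\sum_{j=0}^m\big(|\cP_j\cap H_i|-1\big)_+ .
\]
Sum over all $i$ with $s_i\ge1$. By \eqref{eq:affine} and the induction hypothesis,
the total is at most $m\kappa_m+\sum_j(|\cP_j|-1)\kappa_m=(|\cP|-1)\kappa_m$.
\end{proof}

\begin{lemma}\label{lem:prune}
There is a randomized polynomial-time procedure such that each $f\in\cV$ lying in
at least $k+g$ of the sets $H_i$ is its output with probability at least
$1/(2ng+1)$.
\end{lemma}

\begin{proof}
Let $\eta=1/(2n)$, and start with $V=\cV$. If $V$ is a point, output it. Otherwise
call $i$ \emph{useful} if $V\cap H_i$ is a nonempty proper subset of $V$, and let
$m_i=\dim(V\cap H_i)$. Stop if no index is useful. Otherwise choose a useful $i$
with probability proportional to $m_i+\eta$, replace $V$ by $V\cap H_i$, and repeat.

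We show by induction on $m=\dim V$ that if $f\in V$, then $f$ is output with
probability at least $\eta/(m+\eta)$. This is clear for $m=0$. For $m\ge1$, let $Z$
be the number of indices $i$ with $V\subseteq H_i$. By \eqref{eq:affine},
\[
Zm+\sum_{i\text{ useful}}m_i\le m\kappa .
\]
In particular $Z<k+g$, and at least $k+g-Z$ useful indices satisfy $f\in H_i$. The
total weight of the useful indices is
\[
T\le m(\kappa-Z)+\eta(n-Z)\le(k+g-Z)(m+\eta),
\]
where the second inequality holds because $mg/2\ge\eta n$. The probability of
success is therefore at least
\[
\sum_{i\text{ useful},\ f\in H_i}\frac{m_i+\eta}{T}\cdot\frac{\eta}{m_i+\eta}
\ \ge\ \frac{(k+g-Z)\eta}{T}\ \ge\ \frac{\eta}{m+\eta}.
\]
The lemma follows, since $\dim\cV\le g$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

\noindent The following proposition describes one round of the decoder. It replaces
the current set of coordinates by smaller sets, without increasing the sum of the
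squares of the redundancies.

\begin{proposition}\label{prop:round}
Given $I\subseteq[n]$ with $|I|\ge k+g$ and $\vec y\in\F_q^I\setminus\cC_I$, a
randomized polynomial-time algorithm outputs proper subsets $I_1,\dots,I_L$ of $I$
(possibly $L=0$), each of size at least $k+g$, such that
\begin{equation}\label{eq:potential}
\sum_{j=1}^Lr_{I_j}^2\le r_I^2 .
\end{equation}
With probability at least $1-2^{-3n}$, every $A\subseteq I$ with $|A|\ge k+g$ and
$\vec y|_A\in\cC_A$ is contained in some $I_j$.
\end{proposition}

\begin{proof}
Compute $\vec z$ by Lemma \ref{lem:lift}, and then $e$ and $\cV$ by Lemma
\ref{lem:interpolation}. Reduce $\vec z$ modulo $\tau^e$. Call $f\in\cV$
\emph{close} if it lies in at least $k+g$ of the sets $H_i$. By the two lemmas,
each set $A$ in the statement is contained in $\{i:f\in H_i\}$ for some close $f$.

Consider any $L\ge1$ distinct close polynomials $f_1,\dots,f_L$. Put
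$I_j=\{i\in I:f_j\in H_i\}$ and $r_j=r_{I_j}\ge g$, ordered so that $r_1$ is the
largest. These sets have three properties.
\begin{itemize}
\item[(a)] $I_j\ne I$. This is property 1 of Lemma \ref{lem:lift}.
\item[(b)] $r_1+r_j\le r_I$ for $j\ge2$. Indeed, $f_1-f_j$ is nonzero and has degree
less than $k$, so $|I_1\cap I_j|<k$.
\item[(c)] $\sum_jr_j\le2r_I$. Indeed, Lemma \ref{lem:partition} gives
$\sum_j|I_j|\le|I|+(L-1)\kappa$. Hence $\sum_j(r_j-g/2)\le r_I$, and
$r_j-g/2\ge r_j/2$.
\end{itemize}
If $r_1\le r_I/2$, then \eqref{eq:potential} follows from (c). Otherwise (b) and
(c) give
\[
\sum_jr_j^2\le r_1^2+(r_I-r_1)(2r_I-r_1)=r_I^2+(r_I-r_1)(r_I-2r_1)\le r_I^2 .
\]

By (c) there are at most $2n$ close polynomials. So $O(n^3)$ independent runs of the
procedure of Lemma \ref{lem:prune} find all of them with probability at least
$1-2^{-3n}$. The algorithm outputs the sets $I_j$ of the distinct close polynomials
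that it finds.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:main}}]
The decoder builds a tree of subsets of $[n]$ with root $[n]$. At a node $I$ it
tests whether $\vec y|_I\in\cC_I$. If so, it outputs the unique codeword that agrees
with $\vec y$ on $I$. If not, it applies Proposition \ref{prop:round} to
$\vec y|_I$, and takes the resulting sets as the children of $I$.

Every node has size at least $k+g$, so every output codeword has at least $k+g$
agreements. A child is a proper subset of its parent, so the tree has at most $r$
levels. By \eqref{eq:potential}, the sum of $r_I^2$ over any one level is at most
$r^2$. The tree therefore has at most $r^3\le2^{2n}$ nodes, and the running time is
$\poly(n,\log q)$.

With probability at least $1-2^{-n}$, all applications of Proposition
\ref{prop:round} succeed. Assume that they do, and let $\vec c\in\cC$ agree with
$\vec y$ on a set $A$ of size at least $k+g$. The root contains $A$. Every node
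$I\supseteq A$ with $\vec y|_I\notin\cC_I$ has a child that contains $A$. So the
tree has a node $I\supseteq A$ with $\vec y|_I\in\cC_I$. The codeword output at
this node agrees with $\vec c$ on $A$, and hence equals $\vec c$.
\end{proof}

\section{Bounds on the list size}\label{sec:size}

\noindent Fix $\vec y\in\F_q^n$. For a codeword $\vec c$, let $A_{\vec c}$ be the
set of coordinates on which it agrees with $\vec y$. For a nonempty set $\cP$ of
codewords, we use the weight introduced in \cite{ST}:
\[
\wt(\cP)=\sum_{\vec c\in\cP}|A_{\vec c}|-\Big|\bigcup_{\vec c\in\cP}A_{\vec c}\Big|
=\sum_{i=1}^n\big(|\{\vec c\in\cP:i\in A_{\vec c}\}|-1\big)_+ .
\]

\begin{proof}[\textbf{Proof of Theorem \ref{thm:size}}]
It suffices to prove that $\wt(\cP)\le M_{|\cP|-1}$ whenever $|\cP|\le g+1$. We use
induction on $|\cP|$, the case $|\cP|=1$ being trivial. Let
$I=\bigcup_{\vec c\in\cP}A_{\vec c}$.

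\vspace{5pt}
\noindent\textbf{Case 1. $\vec y|_I\in\cC_I$.} Some codeword agrees with $\vec y$ on
all of $I$. Every other member of $\cP$ agrees with that codeword in at most $k-1$
positions. So at most one of the sets $A_{\vec c}$ has more than $k-1$ elements, and
$\wt(\cP)\le(|\cP|-1)(k-1)$.

\vspace{5pt}
\noindent\textbf{Case 2. $\vec y|_I\notin\cC_I$.} Let $\vec z$ be given by Lemma
\ref{lem:lift}. For each $\vec c\in\cP$, choose $f_{\vec c}\in\cO_N[x]_{<k}$ that
agrees with $\vec z$ on $A_{\vec c}$. The differences of these polynomials span a
space of dimension at most $g$. By Lemma \ref{lem:precision}, there is an $e\ge1$
for which the reductions $f_{\vec c}\bmod\tau^e$ span a regular affine subspace.

Partition $\cP$ into classes $\cP_0,\dots,\cP_u$ according to these reductions. We
have $u\ge1$, since a common reduction would agree with $\vec z$ modulo $\tau$ on
all of $I$, contrary to Lemma \ref{lem:lift}. Let $s_i$ be the number of classes
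that contain some $\vec c$ with $i\in A_{\vec c}$. The reduction of each such class
lies in $H_i$. The $u+1$ reductions span an affine space of dimension at most $u$,
so Lemma \ref{lem:partition} gives $\sum_i(s_i-1)_+\le u\kappa_u=M_u$. By the
induction hypothesis,
\[
\wt(\cP)=\sum_i(s_i-1)_++\sum_{j=0}^u\wt(\cP_j)
\le M_u+\sum_{j=0}^uM_{|\cP_j|-1}\le M_{|\cP|-1}.
\]
The last step uses $M_a+M_b\le M_{a+b}$ and $u+\sum_j(|\cP_j|-1)=|\cP|-1$.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{cor:eps}}]
Let $t=\lceil\epsilon n\rceil$, so that $g\le t\le r$. The codewords within the
given radius are those with at least $k+t$ agreements, and Theorem \ref{thm:main}
finds them. Put
\[
L=1+\Big\lfloor\frac{r-t}{t-(g-3)/2}\Big\rfloor .
\]
Since $2r<(g+1)^2$, the fraction is at most $\frac{2(r-g)}{g+3}<\frac{g^2+1}{g+3}<g$,
so $L\le g$. If $L+1$ codewords had at least $k+t$ agreements each, Theorem
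\ref{thm:size} would give $L\big(t-\frac{L-3}{2}\big)\le r-t$. As $L\le g$, this
contradicts the choice of $L$. So the list has size at most
$L\le1+\frac{r-\epsilon n}{\epsilon n-g/2}$. The second bound follows from
$g/2\le\epsilon n/2$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:exact}}]
We use the main theorem of Brakensiek, Gopi and Makam \cite{BGM}: the $[n,k]$-RS
code over $K=\F_p(x_1,\dots,x_n)$ whose evaluation points are the independent
variables $x_1,\dots,x_n$ satisfies \eqref{eq:exact} for every $L\ge1$.

Fix $L<n$ and sets $A_0,\dots,A_L\subseteq[n]$ with $\sum_j|A_j|\ge n+Lk$. Put
$f_0=0$, and consider the linear equations
\[
f_j(x_i)=f_l(x_i)\qquad(j<l,\ i\in A_j\cap A_l)
\]
in the $Lk$ coefficients of polynomials $f_1,\dots,f_L$ of degree less than $k$. By
the cited theorem, no solution over $K$ has $f_0,\dots,f_L$ pairwise distinct. Since
$K$ is infinite, there is a single pair $j\ne l$ such that $f_j=f_l$ for all
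solutions. Adding the equations $f_j=f_l$ to the system therefore does not increase
its rank.

Choose a nonzero minor of the original system whose size equals this rank. It is a
polynomial in $x_1,\dots,x_n$ of degree at most $Lk^2\le n^3$. If it does not vanish
at $\vec\alpha$, then the original and the enlarged system still have equal rank at
$\vec\alpha$. In that case no $L+1$ distinct codewords of $\cC$ agree with a common
word on the sets $A_0,\dots,A_L$, respectively.

The $\alpha_i$ are independent, and each is uniform on a set of size $\ell^N$. By
the Schwartz-Zippel lemma and a union bound over $L$ and the sets $A_j$, inequality
\eqref{eq:exact} fails with probability at most
$n\cdot2^{n^2}\cdot n^3/\ell^N\le2^{-n}$.

Finally, radius $\frac{L}{L+1}(1-R)$ corresponds to $k+\frac{r}{L+1}$ agreements,
and $\frac{r}{L+1}\ge\sqrt{2r}$ when $L+1\le\sqrt{r/2}$.
\end{proof}

\section{Conclusions and open questions}\label{sec:open}

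\noindent We showed that explicit RS codes can be list-decoded in polynomial time
from $k+O(\sqrt n)$ agreements. The decoder depends essentially on the structure of
the evaluation points, as suggested by the question of Shangguan and Tamo. The
following problems remain.

\begin{enumerate}
\item We do not reach $k+1$ agreements, which would amount to maximum-likelihood
decoding. The term $\sqrt{2r}$ arises because each derivative costs one degree. Is
there a family of RS codes of constant rate that is efficiently decodable from
$k+o(\sqrt n)$ agreements?
\item Our proof needs characteristic greater than $4n^2$. In small characteristic
$x^p$ is a constant of every derivation, and the solution space in Lemma
\ref{lem:interpolation} need not be small. Does Theorem \ref{thm:main} have an
analogue over binary extension fields?
\item At constant rate, the least field size for which Theorem \ref{thm:main} can
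hold lies between $2^{\Omega(\sqrt n)}$ and $2^{O(n^4\log n)}$. What is its order of
magnitude? For larger gaps, can a running time of $\poly(n,1/\epsilon)$ be achieved
over fields of size $(n2^{1/\epsilon})^{O(1)}$?
\item The decoder uses randomness only in Lemma \ref{lem:prune}. A deterministic
polynomial-time replacement for that lemma would make Theorem \ref{thm:main}
deterministic.
\end{enumerate}

{\small
\begin{thebibliography}{99}

\bibitem{AGG} O. Alrabiah, R. Goyal and V. Guruswami. Preprint on explicit
Reed-Solomon codes achieving list-decoding capacity, ECCC, 2026. Cited as [AGG26b]
in \cite{YZ}.

\bibitem{AGL} O. Alrabiah, V. Guruswami and R. Li. Randomly punctured Reed-Solomon
codes achieve list-decoding capacity over linear-sized fields. STOC 2024.

\bibitem{AHS} V. Ashvinkumar, M. Habib and S. Srivastava. Algorithmic improvements
to list decoding of folded Reed-Solomon codes. arXiv:2508.12548, 2025.

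\bibitem{BCPZZ} J. Brakensiek, Y. Chen, A. Putterman, Z. Zhang and K. Z. Zheng.
Algorithmic list decoding of Reed-Solomon codes up to capacity. arXiv:2609.08005,
2026.

\bibitem{BGM} J. Brakensiek, S. Gopi and V. Makam. Generic Reed-Solomon codes
achieve list-decoding capacity. STOC 2023.

\bibitem{CGGGRZ} A. Chatterjee, S. Ghosh, Z. Guo, R. Gurjar, R. Raj and Z. Zhang.
Deterministic constructions of Reed-Solomon codes beyond the Johnson bound.
arXiv:2610.31922, 2026.

\bibitem{CZ} Y. Chen and Z. Zhang. Explicit folded Reed-Solomon and multiplicity
codes achieve relaxed generalized Singleton bounds. STOC 2025.

\bibitem{GGG} V. Gandikota, B. Ghazi and E. Grigorescu. NP-hardness of Reed-Solomon
decoding, and the Prouhet-Tarry-Escott problem. SIAM J. Comput., 2018.

\bibitem{GG} R. Goyal and V. Guruswami. Structure theorems (and fast algorithms)
for list recovery of subspace-design codes. Preprint, 2025.

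\bibitem{GZ} Z. Guo and Z. Zhang. Randomly punctured Reed-Solomon codes achieve the
list decoding capacity over polynomial-size alphabets. FOCS 2023.

\bibitem{GK} V. Guruswami and S. Kopparty. Explicit subspace designs.
Combinatorica, 2016.

\bibitem{GR} V. Guruswami and A. Rudra. Explicit codes achieving list decoding
capacity: error-correction with optimal redundancy. IEEE Trans. Inform. Theory,
2008.

\bibitem{GS} V. Guruswami and M. Sudan. Improved decoding of Reed-Solomon and
algebraic-geometry codes. IEEE Trans. Inform. Theory, 1999.

\bibitem{GV} V. Guruswami and A. Vardy. Maximum-likelihood decoding of Reed-Solomon
codes is NP-hard. IEEE Trans. Inform. Theory, 2005.

\bibitem{GW} V. Guruswami and C. Wang. Linear-algebraic list decoding for variants
of Reed-Solomon codes. IEEE Trans. Inform. Theory, 2013.

\bibitem{GX} V. Guruswami and C. Xing. List decoding Reed-Solomon,
algebraic-geometric, and Gabidulin subcodes up to the Singleton bound. STOC 2013.

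\bibitem{HKS} P. Harsha, M. Kumar and R. Saptharishi. Reed-Solomon codes at
capacity: algorithmic list-decoding and proximity gaps. arXiv:2610.08610, 2026.

\bibitem{Jer} F. G. Jeronimo. Algorithmic list decoding at capacity and optimal
proximity gaps for Reed-Solomon codes. arXiv:2609.05870, 2026.

\bibitem{Kap} I. Kaplansky. \emph{An Introduction to Differential Algebra}.
Hermann, 1957.

\bibitem{KRSW} S. Kopparty, N. Ron-Zewi, S. Saraf and M. Wootters. Improved decoding
of folded Reed-Solomon and multiplicity codes. FOCS 2018.

\bibitem{LO} J. C. Lagarias and A. M. Odlyzko. Solving low-density subset sum
problems. J. ACM, 1985.

\bibitem{LLL} A. K. Lenstra, H. W. Lenstra and L. Lov\'asz. Factoring polynomials
with rational coefficients. Math. Ann., 1982.

\bibitem{RW} A. Rudra and M. Wootters. Every list-decodable code for high noise has
abundant near-optimal rate puncturings. STOC 2014.

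\bibitem{ST} C. Shangguan and I. Tamo. Combinatorial list-decoding of Reed-Solomon
codes beyond the Johnson radius. STOC 2020.

\bibitem{Shoup} V. Shoup. New algorithms for finding irreducible polynomials over
finite fields. Math. Comp., 1990.

\bibitem{WZ} D. Wan and J. Zhang. NP-hardness of bounded distance decoding for
Reed-Solomon codes. arXiv:2609.29120, 2026.

\bibitem{YZ} C. Yuan and R. Zhu. Explicit Reed-Solomon codes over prime fields of
linear size for list decoding up to capacity. arXiv:2612.20746, 2026.

\end{thebibliography}
}
\end{document}
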